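\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\tG}{\widetilde G}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\act}{\triangleright}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[A sharp duality principle]{A sharp duality principle for groups and dual pairs for Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The duality principle for groups relates the frames of a projective unitary representation to the Riesz sequences of a second representation generating its commutant. We show that after a canonical central rescaling it holds, with equal bounds, without any hypothesis relating the Bessel vectors of the two representations. We also determine when the rescaling can be omitted. We then solve the existence problem for dual pairs for all infinite Fuchsian groups and all multipliers. For this we prove that every twisted group von Neumann algebra of a non-elementary Fuchsian group is isomorphic to $L(\F_\infty)$. This settles the remaining cases, including the triangle groups, of a problem of de la Harpe and Voiculescu.
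\end{abstract}
\maketitle

\section{Introduction}

Dutkay, Han and Larson \cite{DHL} showed that the duality principle of Gabor analysis belongs to representation theory, and that finding a dual representation is an isomorphism problem for $\rm II_1$ factors. We give the principle its sharp form and solve this isomorphism problem for Fuchsian groups. First we fix the terminology.

A sequence $\{x_n\}$ in a separable Hilbert space $H$ is a {\it frame} with bounds $0<A\le B$ if
\[
A\|x\|^2\le\sum_n|\ip{x}{x_n}|^2\le B\|x\|^2\qquad(x\in H).
\]
It is {\it Parseval} if $A=B=1$, a {\it frame sequence} if it is a frame for its closed span, and {\it Bessel} if the upper inequality holds. It is a {\it Riesz sequence} with bounds $A,B$ if $A\|c\|_2^2\le\|\sum c_nx_n\|^2\le B\|c\|_2^2$ for all finitely supported $c$. The classical principle \cite{DLL,Ja,RS} says that a Gabor system over a lattice of covolume $v$ is a frame with bounds $A,B$ exactly when the system over the adjoint lattice is a Riesz sequence with bounds $vA,vB$.

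A {\it projective unitary representation} of a countable group $G$ with {\it multiplier} $\mu$ is a map $\pi:G\to U(H)$ with $\pi(e)=I$ and $\pi(g)\pi(h)=\mu(g,h)\pi(gh)$. A vector $\xi$ is called a Bessel, Riesz or frame sequence vector according to the behavior of $\{\pi(g)\xi\}_{g\in G}$. It is a {\it complete frame vector} if this sequence is a frame for $H$, and $\pi$ is a {\it frame representation} if such a vector exists.

\medskip\noindent{\bf Notations.} We write $\B_\pi$ for the space of Bessel vectors of $\pi$, and $\{\chi_g\}$ for the standard basis of $\ell^2(G)$. The left regular representation $\lambda_g\chi_h=\mu(g,h)\chi_{gh}$ generates the von Neumann algebra $L(G,\mu)$, with canonical trace $\tau$, and $L(G)=L(G,1)$. The interpolated free group factors are $L(\F_r)$, $1<r\le\infty$. A {\it Fuchsian group} is a discrete subgroup of $PSL_2(\R)$; it is {\it non-elementary} if it is not virtually cyclic.

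\begin{defi}
Projective unitary representations $\pi$ of $G$ and $\sigma$ of $G^\circ$ on $H$ form a {\it commuting pair} if $\pi(G)'=\sigma(G^\circ)''$. They form a {\it dual pair} if moreover $\pi$ is a frame representation, $\sigma$ has a Riesz vector, and $\B_\pi=\B_\sigma$.
\end{defi}

The principle of \cite{DHL}, in the form given in \cite{BDHLL}, states that for a dual pair with $G^\circ=G$ the complete frame vectors of $\pi$ are the Riesz vectors of $\sigma$. (The arXiv version of \cite{DHL} assumes only $\B_\pi\subseteq\B_\sigma$, which is not enough; see Example \ref{ex-Z}.) The paper \cite{BDHLL} adds a version with several generators. Enstad and Luef \cite{EL} obtain equality of Bessel vectors and Bessel bounds when the two traces involved are aligned. Our first theorem assumes no relation between $\B_\pi$ and $\B_\sigma$.

\begin{theo}\label{thm-dual}
Let $(\pi,\sigma)$ be a commuting pair with $\B_\pi$ and $\B_\sigma$ dense. There is a unique injective positive operator $D$, affiliated with the center of $\pi(G)''$, such that $D^{-1/2}$ maps $\B_\pi$ onto $\B_\sigma$ and preserves optimal Bessel bounds. For $\xi\in\B_\pi$ the following hold.

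(i) $\{\pi(g)\xi\}$ is a frame sequence with bounds $A,B$ if and only if $\{\sigma(h)D^{-1/2}\xi\}$ is a frame sequence with bounds $A,B$.

(ii) If $\sigma$ has a Riesz vector, then $\{\pi(g)\xi\}$ is a frame for $H$ with bounds $A,B$ if and only if $\{\sigma(h)D^{-1/2}\xi\}$ is a Riesz sequence with bounds $A,B$.

(iii) These conditions are equivalent: (a) $D$ and $D^{-1}$ are bounded; (b) $\B_\pi=\B_\sigma$; (c) $\pi$ and $\sigma$ have the same frame sequence vectors. If $\pi$ is a frame representation and $\sigma$ has a Riesz vector, they are also equivalent to: (d) the complete frame vectors of $\pi$ are the Riesz vectors of $\sigma$. Under (a), bounds $A,B$ for $\{\pi(g)\xi\}$ give bounds $A/\|D^{-1}\|$, $B\|D\|$ for $\{\sigma(h)\xi\}$, and these constants are optimal.
\end{theo}

\begin{coro}\label{cor-factor}
Let $(\pi,\sigma)$ be a commuting pair such that $\pi(G)''$ is a factor, $\pi$ has a complete Parseval frame vector $\xi_0$, and $\sigma$ has a Riesz vector. Then $(\pi,\sigma)$ is a dual pair and $D=\|\xi_0\|^2I$.
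\end{coro}

The harder question is whether there is any $\sigma$ to which this applies.

\medskip\noindent{\bf Problem 1} \cite{DHL}{\bf .} {\it Given an infinite group $G$ and a multiplier $\mu$, does every frame representation with multiplier $\mu$ belong to a dual pair with $G^\circ=G$?}\medskip

For $\mu=1$ and ordinary representations $\sigma$, the answer is shown in \cite{DHL} to be positive for abelian groups, amenable ICC groups and $\F_\infty$, and negative for $\Z^2\rtimes SL_2(\Z)$. For $\F_n$ it is shown there to be equivalent to the free group factor problem. That problem was recently solved by OpenAI \cite{OA}: all $L(\F_r)$ are isomorphic. For Fuchsian groups, whose representations on Bergman spaces are the hyperbolic analogues of Gabor representations, Problem 1 leads to a question of de la Harpe and Voiculescu.

\medskip\noindent{\bf Problem 2} \cite{HV}{\bf .} {\it Is $L(G)$ a free group factor for every finitely generated non-elementary Fuchsian group $G$?}\medskip

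This is known when $G$ is not cocompact \cite{Dy1,HV}. Shlyakhtenko \cite{Sh2} proved it for cocompact groups of genus at least two, and of genus one with at least two cone points. He left open genus one with one cone point, and all of genus zero, which includes the triangle groups. We treat all cases, with arbitrary multipliers.

\begin{theo}\label{thm-iso}
If $G$ is a non-elementary Fuchsian group and $\mu$ is any multiplier, then $L(G,\mu)\simeq L(\F_\infty)$.
\end{theo}

\begin{theo}\label{thm-exist}
Let $G$ be an infinite countable group and $\mu$ a multiplier.

(i) If $G$ is Fuchsian, Problem 1 has a positive answer if and only if $G$ is not infinite dihedral. When the answer is positive, $\sigma$ can be taken to be an ordinary unitary representation.

(ii) If $G$ is amenable, every frame representation with multiplier $\mu$ has a dual representation of $G$ with multiplier $\bar\mu$ if and only if $L(G,\mu)$ is abelian, or is of type $\rm II_1$ with trivial or diffuse center.
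\end{theo}

Section 2 proves Theorem \ref{thm-dual} by the classical comparison of traces on an algebra and its commutant. Section 3 proves Theorem \ref{thm-exist}, given Theorem \ref{thm-iso}. The main work is the proof of Theorem \ref{thm-iso} in Section 4, and several ideas there are borrowed. Absorbing a free generator by cocycle flows, which move a long word while hardly moving the generators, is the idea of \cite{OA}. We use it in the semicircular form of \cite{Sh3}, which builds on \cite{Sh1}. The braid invariance of freeness and the differentiation with respect to one face come from the theory of planar master fields \cite{CDG,Le}.

Three ingredients are new. We integrate vector fields of infinite support, which closed orbifolds force on us. We use such a field to fill in a puncture. Finally, we replace the single rotation of \cite{Sh3} by many small ones, which works however small the first $\ell^2$-Betti number is.

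\section{The Duality Principle}

For $\xi\in\B_\pi$ let $\Theta_\xi x=\sum_g\ip{x}{\pi(g)\xi}\chi_g$. This operator intertwines $\pi$ and $\lambda$, so the {\it frame operator} $S_\xi=\Theta_\xi^*\Theta_\xi$ lies in $\pi(G)'$. Also $S_{y\xi}=yS_\xi y^*$ for $y\in\pi(G)'$. The orbit of $\xi$ is a frame with bounds $A,B$ when the spectrum of $S_\xi$ lies in $[A,B]$. It is a Riesz sequence with these bounds when the same holds for the {\it Gram operator} $\Theta_\xi\Theta_\xi^*$. It is a frame sequence with these bounds when their common nonzero spectrum lies in $[A,B]$.

\begin{lem}\label{lem-trace}
Suppose that $\B_\pi$ is dense.

(i) The map $\lambda_g\mapsto\pi(g)$ identifies $\pi(G)''$ with $L(G,\mu)z_\pi$ for a central projection $z_\pi$, and $z_\pi=1$ if $\pi$ has a Riesz vector. We write $\tau_\pi$ for the restriction of $\tau$ to this algebra.

(ii) There is a faithful normal semifinite trace $\Tr_\pi$ on $\pi(G)'$ with $\Tr_\pi(S_\xi)=\|\xi\|^2$ for $\xi\in\B_\pi$.

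(iii) There is $\xi_0\in\B_\pi$ such that $S_{\xi_0}$ is a projection of central support $I$. If $\pi$ is a frame representation, we may take $S_{\xi_0}=I$.
\end{lem}

\begin{proof}
Let $\eta\in\B_\pi$ and let $\Theta_\eta=U|\Theta_\eta|$ be the polar decomposition. Then $U$ intertwines $\pi$ and $\lambda$, and $U^*\chi_e$ generates a Parseval frame for the closed span of $\pi(G)\eta$. Every nonzero invariant subspace contains a nonzero Bessel vector. So $H$ is an orthogonal sum of such spans, with Parseval vectors $\xi_i$, and $\pi$ is contained in a multiple of $\lambda$. If $\eta$ is a Riesz vector, $U^*$ embeds $\lambda$ in $\pi$. This proves (i).

Put $\Tr_\pi(y)=\sum_i\ip{y\xi_i}{\xi_i}$. Then $\Tr_\pi(y^*y)=\sum_{i,j,g}|\ip{y\xi_i}{\pi(g)\xi_j}|^2=\Tr_\pi(yy^*)$, and $\Tr_\pi(S_\xi)=\sum_{i,g}|\ip{\xi_i}{\pi(g)\xi}|^2=\|\xi\|^2$. Since $\sum S_{\xi_i}=I$, (ii) follows.

For (iii), apply the first step to a suitably weighted sum of a maximal family of Bessel vectors with orthogonal central supports, or to a complete frame vector.
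\end{proof}

Let $(\pi,\sigma)$ be as in Theorem \ref{thm-dual}. The algebra $\pi(G)'=\sigma(G^\circ)''$ carries the two faithful normal traces $\Tr_\pi$ and $\tau_\sigma$. We define $D$ as their central Radon--Nikodym derivative:
\[
\Tr_\pi=\tau_\sigma(D\,\cdot\,).
\]

\begin{prop}\label{prop-gram}
Let $\xi\in\B_\pi$ and let $T\ge0$ be affiliated with the center. Then $T\xi$ is defined and belongs to $\B_\sigma$ if and only if $T^2DS_\xi$ is bounded. In that case the Gram operator of $\{\sigma(h)T\xi\}$ is right multiplication by $T^2DS_\xi$ on $\ell^2(G^\circ)$.
\end{prop}

\begin{proof}
For a finite sum $y=\sum c_h\sigma(h)$, Lemma \ref{lem-trace}(ii) and monotone convergence give
\begin{equation}\label{eq-gram}
\Big\|\sum c_h\sigma(h)T\xi\Big\|^2=\Tr_\pi(yT^2S_\xi y^*)=\tau_\sigma(y\,T^2DS_\xi\,y^*).
\end{equation}
The left side is the quadratic form of the Gram operator at $c$. The right side is that of right multiplication.
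\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-dual}.}
Take $T=D^{-1/2}$. Then $D^{-1/2}\xi\in\B_\sigma$, and its Gram operator has the same nonzero spectrum as $S_\xi$. If $z_\sigma=1$, the two spectra are equal. This proves (i), (ii) and the equality of optimal Bessel bounds.

Let $D'$ be the operator attached to $(\sigma,\pi)$. Let $p\ne0$ be a central projection on which $D^{\pm1}$ and $D'^{\pm1}$ are bounded. Applying the above twice to $p\xi_0$ gives $\|p(DD')^{-1}\|=1$. As $p$ is arbitrary, $D'=D^{-1}$, so $D^{-1/2}\B_\pi=\B_\sigma$. Testing on the same vectors $p\xi_0$ proves uniqueness.

For (iii), take $T=1$. By Proposition \ref{prop-gram} and its analogue for $(\sigma,\pi)$, (a) implies the other conditions and the stated bounds. Conversely, $DS_{\xi_0}$ has the same nonzero spectrum as $D$. So (c) and (d) each imply (a), and the constants are attained at $\xi_0$. Finally, (b) implies that $D$ is bounded, and by symmetry that $D^{-1}$ is bounded. \qed

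\medskip\noindent{\bf Proof of Corollary \ref{cor-factor}.}
The closures of $\B_\pi$ and $\B_\sigma$ are nonzero and invariant under both $\pi(G)''$ and $\pi(G)'$, so they equal $H$. The operator $D$ is the scalar $\Tr_\pi(I)=\|\xi_0\|^2$. \qed

\begin{rem}
The case of several generators needs no further argument. For Bessel vectors $\xi_{ij}$, the frame operator of $\{\bigoplus_j\pi(g)\xi_{ij}\}_{g,i}$ is the matrix $[\sum_i\Theta^*_{\xi_{ij}}\Theta_{\xi_{ik}}]_{j,k}$. Apply \eqref{eq-gram} to $\sum_jy_j\xi_{ij}$ and sum over $i$. This shows that right multiplication by that matrix is the Gram operator of $\{\bigoplus_i\sigma(h)D^{-1/2}\xi_{ij}\}_{h,j}$. So (ii) holds for these two systems, which gives the duality of multi-frames and super-frames of \cite{BDHLL} with exact bounds.
\end{rem}

\begin{exam}\label{ex-Z}
Let $\Z$ act on $L^2[0,1]$ by $\pi(n)=e^{2\pi int}$ and $\sigma(n)=e^{2\pi in\sqrt t}$. This is a commuting pair with $D=2\sqrt t$, and $D^{-1/2}1$ is a Riesz vector for $\sigma$. The function $1$ generates an orthonormal basis under $\pi$. Under $\sigma$ it generates a Bessel sequence that is not a frame sequence.
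\end{exam}

\section{The Existence Problem}

The following criterion extends \cite[Theorem 1.2]{DHL} beyond factors.

\begin{prop}\label{prop-crit}
A frame representation $\pi$ has a dual representation of $G^\circ$ with multiplier $\nu$ if and only if there is an isomorphism $\Phi:L(G^\circ,\nu)\to\pi(G)'$ with $C^{-1}\tau\le\Tr_\pi\circ\Phi\le C\tau$ for some $C$. For factors the inequalities are automatic.
\end{prop}

\begin{proof}
Necessity follows from Lemma \ref{lem-trace}(i) and Theorem \ref{thm-dual}(iii). Conversely, $\sigma=\Phi\circ\lambda$ is contained in a multiple of $\lambda$, so $\B_\sigma$ is dense, and $z_\sigma=1$. The inequalities say that $D^{\pm1}$ are bounded, so $\B_\pi=\B_\sigma$. By Proposition \ref{prop-gram}, a complete Parseval frame vector of $\pi$ is a Riesz vector of $\sigma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-exist}.}
Put $\mathcal R=\lambda(G)'\simeq L(G,\bar\mu)$. The frame representations are the restrictions of $\lambda$ to nonzero projections $P\in\mathcal R$. Their commutants are the corners $P\mathcal RP$.

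(ii) If all these duals exist, every nonzero corner is isomorphic to $\mathcal R$. So $\mathcal R$ is abelian if it has a nonzero abelian projection, and it is a factor if its center has an atom. This proves necessity.

Conversely, if $\mathcal R$ is abelian, then $\mathcal R\simeq L^\infty(\widehat G)$ is diffuse. If $\mathcal R$ is of type $\rm II_1$, then by Connes' theorem \cite{Co} each corner is the tensor product of its center with the hyperfinite $\rm II_1$ factor. A trace is determined by its restriction to the center, and all nonatomic standard probability spaces are isomorphic. So in each case there is an isomorphism $\mathcal R\to P\mathcal RP$ that scales the trace by a constant, and Proposition \ref{prop-crit} applies.

(i) If $G$ is non-elementary, then $\mathcal R\simeq L(\F_\infty)\simeq L(G)$ by Theorem \ref{thm-iso}. The nonzero corners of $L(\F_\infty)$ are isomorphic to it \cite{Dy2,Ra}, so Proposition \ref{prop-crit} applies with $\nu=1$. Otherwise $G$ is $\Z$ or infinite dihedral, and all its multipliers are coboundaries. The first case is covered by (ii). In the second, $L(G)$ is not abelian but has a nonzero abelian corner, and the corresponding representation has no dual. \qed

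\begin{exam}
Let $G$ be any lattice in $PSL_2(\R)$, of hyperbolic coarea $v$. For real $\alpha>1$ it acts projectively, by $\pi_\alpha$, on the holomorphic functions on the upper half-plane $\HH$ that are square integrable for $y^{\alpha-2}dx\,dy$. This space has von Neumann dimension $D=(\alpha-1)v/4\pi$ (see \cite{Jo}), so $\pi_\alpha$ is a frame representation when $D\le1$. For every such $G$ and $\alpha$ we obtain a unitary representation $\sigma$ of $G$ with the following property: $\{\pi_\alpha(g)f\}$ is a frame with bounds $A,B$ if and only if $\{\sigma(g)f\}$ is a Riesz sequence with bounds $DA,DB$. Our proof gives no formula for $\sigma$.
\end{exam}

\section{The Isomorphism Theorem}

For cocompact $G$ we show first that $L(G,\mu)*L(\Z)$ is a free group factor, and then that it is isomorphic to $L(G,\mu)$. Both steps use the same lemma.

\subsection{A transport lemma}
A {\it tuple} $(x,s)$ consists of unitaries $x_1,\dots,x_l$ and a self-adjoint $s$ in a von Neumann algebra with a faithful normal tracial state $\tau$. Let $\mathcal P$ be the $*$-algebra of noncommutative polynomials in $x_j^{\pm1}$ and $s$. For a finite real combination $\eta$ of words in $x^{\pm1}$, put $\eta\act Z=\sum_w\eta(w)\,wZw^{-1}$.

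Fix such combinations $\eta_1,\dots,\eta_l,m$, where $m$ is a convex combination. Fix self-adjoint $Y,Q_j,W\in\mathcal P$, where $W$ does not involve $s$. Consider the vector field
\begin{equation}\label{eq-field}
\delta x_j=i\Big(Q_j+\eta_j\act\sum_{k\ge0}m^k\act Y\Big)x_j,\qquad\delta s=W.
\end{equation}
At a tuple where the series converges, the Leibniz rule defines $\delta P$ for $P\in\mathcal P$.

\begin{lem}\label{lem-transport}
For $0\le t\le1$ let $(x^t,s^t)$ be a tuple generating $N_t$, and write $\tau_t$ for the trace of an expression evaluated at it. Suppose that, for some constants $R$, $C$ and $0<q<1$, we have $\|s\|\le R$ and $\|m^k\act Y\|\le Cq^k$ at all these tuples, and that
\begin{equation}\label{eq-cont}
\frac d{dt}\tau_t(P)=\tau_t(\delta P)\qquad(P\in\mathcal P).
\end{equation}
Then $N_0\simeq N_1$. If the tuple does not depend on $t$, there is a one-parameter group $\alpha_t$ of trace-preserving automorphisms of $N_0$ with $\frac d{dt}\alpha_t(P)=\alpha_t(\delta P)$ in $L^2$.
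\end{lem}

\begin{proof}
Let $L$ bound $\|W\|$ on all tuples. We work with all tuples satisfying $\|s\|\le R+2L$, and enlarge $C$ so that $\|Y\|\le C$ on them. Lipschitz constants refer to $\|\cdot\|_2$. We use the standard fact that a $1$-Lipschitz real function is $1$-Lipschitz on self-adjoint operators for this norm.

{\it Truncation.} Let $f_k$ be the nearest point map from $\R$ to $[-Cq^k,Cq^k]$. Put $Y_0=Y$ and $Y_{k+1}=f_{k+1}(m\act Y_k)$. Replacing $m^k\act Y$ by $Y_k$ in \eqref{eq-field} gives a bounded field $V$ on all tuples. It agrees with $\delta$ at each $(x^t,s^t)$.

Given $n$, choose real polynomials $p_k$ that are $1$-Lipschitz on $[-2C,2C]$ and within $Cq^n/n^2$ of $f_k$ there. Define $Y^n_k$ for $k<n$ by the same recursion with $p_k$ in place of $f_k$. Let $V^n$ be the polynomial field obtained from $\sum_{k<n}Y_k^n$. We have $\|Y_k^n\|\le2Cq^k$ and $\|Y_k^n-Y_k\|_2\le kCq^n/n^2$. At every tuple $m\act$ is an $L^2$-contraction, so
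\[
\operatorname{Lip}(Y^n_{k+1})\le\operatorname{Lip}(Y^n_k)+\mathrm{const}\cdot q^k .
\]
Hence there is $C_1$, independent of $n$, with
\begin{equation}\label{eq-loglip}
\operatorname{Lip}(V^n)\le C_1n,\qquad\|V^n-V\|_2\le C_1q^n .
\end{equation}

{\it The flow.} The flow $\Phi^n_t$ of $V^n$ exists in operator norm, takes tuples to tuples, and increases $\|s\|$ by at most $L|t|$. For $|t|\le1$, Gronwall's inequality gives
\[
\operatorname{Lip}(\Phi^n_t)\le e^{C_1n|t|},\qquad\|\Phi_t^{n+1}-\Phi_t^n\|_2\le2C_1q^ne^{C_1n|t|}.
\]
Choose $0<t_0\le1$ with $qe^{2C_1t_0}<1$. For $|t|\le t_0$, the maps $\Phi^n_t$ converge in $L^2$ to a solution $\Phi_t$ of the integral equation of $V$. The two estimates also allow us to pass to the limit in the group law, so $\Phi_t\Phi_v=\Phi_{t+v}$ when $|t|,|v|,|t+v|\le t_0$. In particular $\Phi_{-t}\Phi_t=\mathrm{id}$. Thus $\Phi_t(x,s)$ generates the same algebra as $(x,s)$.

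{\it The distribution.} Fix $P\in\mathcal P$ and put $F_v=P\circ\Phi^n_v$. The Euler polygons of $V^n$ are polynomials. They converge to $\Phi_v^n$ in operator norm together with their first derivatives, uniformly in the tuple and in $|v|\le t_0$. So \eqref{eq-cont} extends to $\partial_t\tau_t(F_v)=\tau_t(dF_v[V])$. Also $\partial_v\tau_t(F_v)=\tau_t(dF_v[V^n])$, and both derivatives are jointly continuous. For $|t'-t|\le t_0$, \eqref{eq-loglip} therefore gives
\[
|\tau_{t'}(P)-\tau_t(P\circ\Phi^n_{t'-t})|=\Big|\int_t^{t'}\tau_v\big(dF_{t'-v}[V-V^n]\big)\,dv\Big|\le C_P\,e^{C_1nt_0}q^n\longrightarrow0 .
\]
Thus $\Phi_{t'-t}(x^t,s^t)$ generates $N_t$ and has the distribution of $(x^{t'},s^{t'})$. Hence $N_t\simeq N_{t'}$, and finitely many steps give $N_0\simeq N_1$.

In the stationary case, $\alpha_t(x,s)=\Phi_t(x,s)$ defines a local one-parameter group of automorphisms, which extends to $\R$. The integral equation gives its derivative.
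\end{proof}

\subsection{Filling a puncture}
From now on $G$ is cocompact. Choose a free subgroup $\Lambda\subset G$ of rank two. The surface $\HH/\Lambda$ deformation retracts onto an embedded wedge of two circles, whose preimage is a properly embedded tree in $\HH$. Let $o$ be a vertex of this tree, $h_1,h_2$ the corresponding basis of $\Lambda$, and $\mathsf e_i$ the edge from $o$ to $h_io$.

Choose $z$ near $o$, with trivial stabilizer and on no $G$-translate of the tree. Join $z$ to $o$ by a short arc $\mathsf e_0$ meeting the tree only at $o$ and $Gz$ only at $z$. Attaching the arcs $\Lambda\mathsf e_0$ gives an embedded tree $\mathcal T$ that meets $Gz$ exactly in its leaves $\Lambda z$. Let $\mathcal C$ be a small circle around $z$ that meets $G\mathcal T$ only in one transverse crossing of $\mathsf e_0$. Take another point $p_0\in\mathcal C$ as base point.

Put $X=\HH\setminus Gz$ and $K=\pi_1(X,p_0)$. Let $\tG$ be the group of lifts of elements of $G$ to the universal cover $\widetilde X$, so $\tG/K=G$. We denote images in $G$ by bars. As the fundamental group of a punctured compact orbifold, $\tG$ is a free product of cyclic groups $\langle a_1\rangle,\dots,\langle a_l\rangle$.

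Fix a lift of $\mathcal T\cap X$, keeping the names of its edges. Let $g_1,g_2\in\tG$ be the lifts of $h_1,h_2$ that preserve it. Lift $\mathcal C$ to a path that crosses $\mathsf e_0$. This path runs from a point $\tilde p_0$ to $d\tilde p_0$, where $d\in K$. An element $h\in\tG$ is a homotopy class of paths in $X$ from $p_0$ to $\bar hp_0$, and $hdh^{-1}$ is the lasso along this path around $\bar h\mathcal C$.

Call a transversal $T\subset\tG$ for $K$ a {\it lasso system} if $\{hdh^{-1}:h\in T\}$ is a free basis of $K$. We need two facts of plane topology.
\begin{enumerate}
\item[(T1)] Every finite subset of $\langle g_1,g_2\rangle$ lies in a lasso system.
\item[(T2)] If $\gamma$ is an infinite simple ray in $\mathcal T$ starting at $z$ and $f\in G$, some lasso system is represented by paths avoiding $f\gamma$.
\end{enumerate}
For (T1), a finite subtree of $\mathcal T$ has a disc neighborhood whose only punctures are its leaves in $\Lambda z$. The lassos along the subtree form a basis for this punctured disc, and the basis extends along an exhaustion of $\HH$ by discs. For (T2), $\HH\setminus f\gamma$ is a plane, so $\pi_1(X\setminus f\gamma)$ has a basis of lassos around the punctures other than $fz$. By van Kampen's theorem, any lasso around $fz$ whose tail avoids $f\gamma$ completes it to a basis of $K$.

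\begin{lem}\label{lem-braid}
Let $(d_i)$ and $(k_id_ik_i^{-1})$ be bases of a free group $K$. Let $(B_i)$ be freely independent abelian subalgebras of a tracial von Neumann algebra, and let $v$ be a unitary representation of $K$ in it with $v(d_i)\in B_i$. Then the algebras $v(k_i)B_iv(k_i)^*$ are freely independent.
\end{lem}

\begin{proof}
Only finitely many $i$ matter at a time. Retract $K$ onto a finitely generated free factor containing the relevant $d_i$ and $k_i$. The surviving conjugates generate this factor, so they form a basis of it. We may thus assume that $K$ has finite rank.

By McCool's theorem \cite{Mc}, the second basis is obtained from the first by a sequence of moves, each conjugating one basis element by another or by its inverse. Conjugating one member of a free family by a unitary in another member preserves freeness. Finally, $k_i$ is determined up to a power of $d_i$ on the right, and $v(d_i)$ commutes with $B_i$.
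\end{proof}

For an oriented properly embedded line $\gamma\subset\widetilde X$ avoiding $\tG\tilde p_0$, let $I(\gamma,g)$ be its intersection number with a path from $\tilde p_0$ to $g\tilde p_0$. We choose the sign so that the crossing of $\mathsf e_0$ by the lift of $\mathcal C$ counts $+1$. Then $I(\gamma,gg')=I(\gamma,g)+I(g^{-1}\gamma,g')$. Put $\ell_i=\mathsf e_0+\mathsf e_i-g_i\mathsf e_0$ and define elements of $\R\tG$ by
\[
b(g)=\frac12\sum_{i=1,2}\ \sum_{h\in\tG}I(h\ell_i,g)\,h,\qquad m=\frac12(g_1^{-1}+g_2^{-1}).
\]
Then $b$ is a cocycle, that is, $b(gg')=b(g)+gb(g')$. By the choice of $\mathcal C$,
\begin{equation}\label{eq-bd}
b(d)=1-m .
\end{equation}

\begin{prop}\label{prop-fill}
$L(G,\mu)*L(\Z)\simeq L(\tG)$.
\end{prop}

\begin{proof}
Every projective representation of $\tG$ can be rescaled to a representation. So the regular representation $\lambda$ with multiplier $\mu$ lifts to a representation of $\tG$, in which $d$ is a scalar $\zeta$.

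{\it Step 1: a path of algebras.} Fix a lasso system $T$. Let $B$ be generated by free variables $s_h$, $h\in T$, each uniformly distributed on $[-\pi,\pi]$. Given real parameters $r=(r_f)_{f\in G}$, define a representation $v$ of $K$ and elements $s_g$, $g\in\tG$, by
\[
v(hdh^{-1})=\zeta e^{ir_{\bar h}s_h},\qquad s_{kh}=v(k)s_hv(k)^*\qquad(h\in T,\ k\in K).
\]
The first formula then holds for all $h\in\tG$. By Lemma \ref{lem-braid},
\begin{equation}\label{eq-free}
(s_h)_{h\in T'}\text{ is a free family for every lasso system }T'.
\end{equation}

Now let all $r_f$ equal $t$. Since $gT$ is a lasso system, $s_h\mapsto s_{gh}$ $(h\in T)$ defines a trace-preserving endomorphism $\theta_g$ of $B$. Checking on generators gives $\theta_g(v(k))=v(gkg^{-1})$, and hence $\theta_g(s_h)=s_{gh}$ for all $h\in\tG$. So $\theta$ is an action of $\tG$, and $\theta_k=\Ad v(k)$ for $k\in K$.

Let $N_t$ be the associated cocycle crossed product of $B$ by $G$. It is generated by $B$ and a representation $u$ of $\tG$ that implements $\theta$ and extends $v$, and $\tau(Bu_g)=0$ for $g\notin K$. The tuple $x_j=u_{a_j}$, $s=s_e$ generates $N_t$.

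For $t=0$, $v$ is scalar and $\theta$ permutes the free variables, so $N_0=L(G,\mu)*W^*(s)$. For $t=1$, the unitaries $v(hdh^{-1})$, $h\in T$, are free Haar unitaries generating $B$, so $N_1=L(\tG)$.

{\it Step 2: the field.} We apply Lemma \ref{lem-transport} with $\eta_j=b(a_j)$, $Y=s$ and $Q_j=W=0$, writing elements of $\tG$ as words in the $a_j$. By (T1) and \eqref{eq-free}, the $s_h$ with $h\in\langle g_1,g_2\rangle$ are free. Centered free variables satisfy $\|\sum y_i\|\le\max\|y_i\|+2(\sum\|y_i\|_2^2)^{1/2}$ \cite{Vo}. Hence $\|m^k\act s\|\le3\pi2^{-k/2}$. The same inequality shows that
\[
\sum_km^k\act s=\sum_w2^{-|w|}s_{w^{-1}},
\]
where $w$ runs over the positive words in $g_1,g_2$, converges unconditionally in norm.

Since $b$ is a cocycle, $\delta u_g=i\Xi(g)u_g$ and $\delta s_g=i[\Xi(g),s_g]$, where $\Xi(g)=b(g)\act\sum_km^k\act s$. Let $\omega\in\{1,2\}^{\mathbb N}$ be uniformly random and put $w_k=g_{\omega_1}\cdots g_{\omega_k}$. The sum $\sum_{k\ge0}w_k\ell_{\omega_{k+1}}$ telescopes to a lift $\gamma_\omega$ of a simple ray in $\mathcal T$ starting at $z$. Grouping the terms of $\Xi(g)$ by their image in $G$ gives
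\begin{equation}\label{eq-rays}
\Xi(g)=\sum_{f\in G}\E_\omega\,\Xi_{f,\omega}(g),\qquad\Xi_{f,\omega}(g)=\sum_{\bar h=f}I(h\gamma_\omega,g)\,s_h .
\end{equation}
The second sum is finite. For $k\in K$ we have $\Xi_{f,\omega}(kg)=\Xi_{f,\omega}(k)+u_k\Xi_{f,\omega}(g)u_k^*$.

{\it Step 3: equation \eqref{eq-cont}.} A monomial in $\mathcal P$ has the form $s_{h'}\cdots s_{h''}u_g$. If $g\notin K$, both sides of \eqref{eq-cont} vanish. So it suffices to consider a product $F$ of letters $s_h$ $(h\in\tG)$ and $u_k$ $(k\in K)$. Let $\Psi(r)$ be its trace in $B$ for general parameters $r$, with $u_k=v(k)$. This is a smooth function of finitely many $r_f$.

Define $\delta_{f,\omega}F$ by the Leibniz rule, using $\Xi_{f,\omega}$ in place of $\Xi$. By the cocycle identity above, the result is unchanged when $F$ is rewritten using $u_{kk'}=u_ku_{k'}$ and $s_{kh}=u_ks_hu_k^*$.

Choose a lasso system $T'$ by (T2) for the ray $f\gamma_\omega$. Rewrite $F$ as a word, independent of $r$, in $s_h$ and $u_{hdh^{-1}}^{\pm1}$ with $h\in T'$. By \eqref{eq-free}, $\Psi(r)$ is the trace of this word evaluated at a fixed free family $(s_h)$ and at the unitaries $\zeta e^{ir_{\bar h}s_h}$. The paths of $T'$ avoid the ray, and of the circles $\bar h\mathcal C$ only $f\mathcal C$ crosses it. So for $h\in T'$,
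\[
\delta_{f,\omega}s_h=0,\qquad\delta_{f,\omega}u_{hdh^{-1}}=\begin{cases}is_hu_{hdh^{-1}},&\bar h=f,\\0,&\bar h\ne f.\end{cases}
\]
This is differentiation with respect to $r_f$. Therefore $\tau(\delta_{f,\omega}F)=\partial\Psi/\partial r_f$ for every $\omega$. Averaging over $\omega$ and summing over $f$ by \eqref{eq-rays}, we obtain
\[
\tau_t(\delta F)=\sum_f\frac{\partial\Psi}{\partial r_f}(t,t,\dots)=\frac d{dt}\tau_t(F).
\]
Lemma \ref{lem-transport} now gives $N_0\simeq N_1$.
\end{proof}

\subsection{Absorbing a free generator}
We view $\ell^2(G)$ as $L^2(L(G))$, so that products are convolutions. Haagerup's inequality \cite{Ha} gives $\|\bar m^k\|\le(k+1)2^{-k/2}$. Hence $\kappa=\sum_k\bar m^k$ belongs to $L(G)$. For a cocycle $b':\tG\to\R G$, put
\begin{equation}\label{eq-c}
c(g)=b'(g)-\overline{b(g)}\,\kappa\,b'(d)\in L(G),
\end{equation}
where the bar still denotes the image in $\R G$. By \eqref{eq-bd}, $c(d)=0$. So $c$ vanishes on $K$ and is a cocycle of $G$ with real coefficients.

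\begin{lem}\label{lem-words}
There are a cocycle $c$ of the form \eqref{eq-c} and elements $w_n\in G$ such that:

(i) $\|c(w_n)\|_2\to\infty$ and $\|c(w_n)\|_4\le C\|c(w_n)\|_2$;

(ii) for all $g,h\in G$ and all large $n$, we have $gw_n^{-1}h\ne w_n$, and also $gw_nh\ne w_n$ unless $g=h=e$.
\end{lem}

\begin{proof}
The first $\ell^2$-Betti number of $G$ is $-\chi(G)>0$ \cite{Lu}. So there is a real cocycle $G\to\ell^2(G)$ that is not a coboundary. Since $\tG$ is a free product of cyclic groups, this cocycle is a pointwise limit of cocycles $b':\tG\to\R G$. Then $b'(d)\to0$, so it is also the limit of the corresponding cocycles \eqref{eq-c}. Coboundaries form a closed set because $G$ is nonamenable. Hence some $c$ of the form \eqref{eq-c} is not a coboundary.

Let $\mathbf w_n$ be the simple random walk for a finite symmetric generating set, and let $A=\E\,\mathbf w_1\in L(G)$. By Kesten's theorem $\|A\|<1$. Put $\eta=(1-A)^{-1}\E\,c(\mathbf w_1)\in L(G)$ and $c_0(g)=c(g)-(1-g)\eta$. Then $c_0\neq0$ and $\E\,c_0(\mathbf w_1)=0$. So $\xi_n=c_0(\mathbf w_n)$ is a martingale with increments bounded in operator norm, and $\E\|\xi_n\|_2^2$ is a positive multiple of $n$.

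Expand $\|\xi_{n+1}\|_4^4$ in the last increment. The linear terms have mean zero, and the higher terms are $O(1+\|\xi_n\|_2^2)$. Hence $\E\|\xi_n\|_4^4=O(n^2)$. Note that $\|\cdot\|_2\le\|\cdot\|_4$ and that $c-c_0$ is bounded in operator norm. By the Paley--Zygmund and Markov inequalities, for large $n$ both $\|c(\mathbf w_n)\|_2$ and $\|c(\mathbf w_n)\|_4$ are comparable to $\sqrt n$ with probability bounded away from zero.

By a diagonal argument, it remains to show that each equation excluded in (ii) holds for $\mathbf w_n$ with probability tending to $0$. Centralizers of nontrivial elements of $G$ are cyclic. A coset of a cyclic subgroup has probability at most $\|A\|^n$, since the associated quasi-regular representation is weakly contained in the regular one. This deals with $gwh=w$.

The other equation is $wg^{-1}w=h$. Write $\mathbf w_n=xy$ as a product of two independent halves, and let $y'$ be an independent copy of $y$. By Cauchy--Schwarz, the square of our probability is at most the probability that both $xy$ and $xy'$ are solutions. In that case $g^{-1}x$ conjugates $y'y^{-1}$ to $y'^{-1}y$. So either $y=y'$, or $x$ lies in a coset of a cyclic subgroup determined by $y,y'$. Both events have probability tending to $0$.
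\end{proof}

\begin{prop}\label{prop-absorb}
$L(G,\mu)\simeq L(G,\mu)*L(\Z)$.
\end{prop}

\begin{proof}
Let $M=L(G,\mu)$, with canonical unitaries $u_g$ $(g\in G)$ and generators $x_j=u_{\bar a_j}$. Let $N=M*W^*(s)$, where now $s$ is a standard semicircular element. By a {\it reduced word} we mean $y_0p_1(s)y_1\cdots p_k(s)y_k$ with $k\ge1$, where the $y_i$ lie in the span of the $u_g$, and the $p_i(s)$ and $y_1,\dots,y_{k-1}$ are centered. Reduced words are orthogonal to $M$. We use the Wick formula
\begin{equation}\label{eq-wick}
\tau(sP)=\sum_{P=P'sP''}\tau(P')\tau(P'')
\end{equation}
for monomials $P$ in $s$ and the $u_g$. We also use the estimate
\begin{equation}\label{eq-fock}
\|\eta\act(u_gsu_{g'})\|\le2\|\eta\|_2\qquad(\eta\in\ell^2(G)).
\end{equation}
To see it, realize $s$ as $\mathsf l+\mathsf l^*$ with $\mathsf l^*y\mathsf l=\tau(y)$ for $y\in M$. The operators $u_hu_g\mathsf lu_{g'}u_h^*$, $h\in G$, are isometries with orthogonal ranges, and so are the adjoints of the operators $u_hu_g\mathsf l^*u_{g'}u_h^*$.

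{\it Step 1: a sequence of flows.} Take $c$ and $w=w_n$ from Lemma \ref{lem-words}. Approximate $c(w)^*/\|c(w)\|_2^2$ in $\ell^2$ by $\varphi_n\in\R G$, and put $c_n(g)=c(g)\varphi_n$. By Lemma \ref{lem-words}(i) we can arrange that
\begin{equation}\label{eq-cn}
c_n(w)(e)=1,\qquad\sup_n\|c_n(w_n)\|_2<\infty,\qquad\|c_n(g)\|_2\to0\quad(g\in G).
\end{equation}
Put $Z_n=su_w^*+u_ws$ and $J_n=i(u_w^*-u_w)$, and define a $*$-derivation by
\[
\delta_nu_g=i\,(c_n(g)\act Z_n)\,u_g,\qquad\delta_ns=-J_n .
\]
By \eqref{eq-c} this field has the form \eqref{eq-field}, with $\eta_j=b(a_j)$, $Y=-b'(d)\varphi_n\act Z_n$ and $Q_j=b'(a_j)\varphi_n\act Z_n$. By \eqref{eq-fock}, $\|m^k\act Y\|=O(2^{-k/2})$.

We check that $\tau\circ\delta_n=0$. Let $\partial$ be the derivation with $\partial s=0$ and
\[
\partial u_g=i\sum_hc_n(g)(h)\big(u_h\otimes u_w^*u_h^*u_g+u_hu_w\otimes u_h^*u_g\big).
\]
Thus $\delta_nu_g$ arises from $\partial u_g$ by replacing $\otimes$ with $s$. The cocycle identity gives $c_n(w^{-1})(w^{-1})=-c_n(w)(e)=-1$, so $(\tau\otimes\tau)(\partial u_g)=\tau(J_nu_g)$. It follows that $(\tau\otimes\tau)(\partial P)=\tau(J_nP)$ for every polynomial $P$, because both sides vanish on reduced words.

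Now let $P$ be a monomial. For each occurrence of $s$ in $P$, let $P_j$ be the word obtained by reading $P$ cyclically from that occurrence and omitting it. Apply \eqref{eq-wick} to the letter $s$ inserted by $\delta_n$. This gives
\[
\tau(\delta_nP)=\sum_j(\tau\otimes\tau)(\partial P_j)-\sum_j\tau(J_nP_j)=0 .
\]

Lemma \ref{lem-transport} provides flows $\alpha^n_t$ on $N$. By \eqref{eq-fock} and \eqref{eq-cn}, $\|\alpha_t^n(y)-y\|_2\to0$ for all $y\in M$ and all $t$, and $\|\delta_nJ_n\|_2$ is bounded.

{\it Step 2: expansion to second order.} For polynomials $P',P''$ we have
\begin{equation}\label{eq-coarse}
\tau(J_nP'J_nP'')\longrightarrow2\tau(P')\tau(P'').
\end{equation}
For $P'=u_g$ and $P''=u_h$ this follows from Lemma \ref{lem-words}(ii). If either one is a reduced word, the left side vanishes for large $n$ by freeness, since $w_n\to\infty$.

Let $\mathcal H\supset L^2(N)$ be a Hilbert space ultrapower of $L^2(N)$. On it consider the unitary group $U_t=(\alpha^n_t)_n$ and the vector $J=(J_n)_n$. The orbit $U_tJ$ is Lipschitz, and $U_ts=s-\int_0^tU_vJ\,dv$. So $U$ is strongly continuous on the closed invariant subspace generated by $s$ and $J$. By the spectral theorem, the derivative $J'=\lim_{t\to0}(U_tJ-J)/t$ exists in that subspace. Thus
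\[
U_ts=s-tJ-\tfrac12t^2J'+o(t^2).
\]

The group $U$ fixes $M$ and is multiplicative on bounded sequences. Hence a monomial $P$ satisfies $U_{-t}P=P+t\sum_{P=P'sP''}P'JP''+O(t^2)$. By \eqref{eq-coarse} and \eqref{eq-wick},
\[
\ip{J'}{P}=\lim_{t\to0}t^{-1}\ip{J}{U_{-t}P-P}=\sum_{P=P'sP''}\ip{J}{P'JP''}=2\ip sP .
\]
So $J'-2s$ is orthogonal to $L^2(N)$. Put $\rho(t)=U_ts-(1-t^2)s+tJ$. Both $\rho(t)$ and $U_{-t}\rho(t)$ equal $-\frac12t^2(J'-2s)+o(t^2)$. Therefore there is a function $\epsilon(t)$, tending to $0$ as $t\to0$, with
\begin{equation}\label{eq-error}
\|\rho(t)\|^2+2|\ip{\rho(t)}{U_t\xi}|<\epsilon(t)\,t^2\qquad(\xi\in L^2(N),\ \|\xi\|_2\le1).
\end{equation}

{\it Step 3: many small rotations.} Fix $0<t<1$. Suppose that a trace-preserving automorphism $\beta$ satisfies
\[
\beta(s)=as+y+\xi,\qquad0\le a\le1,\quad y\in M,\quad\|\xi\|_2\le1 .
\]
Then
\[
\alpha^n_t\beta(s)=a(1-t^2)s+(y-atJ_n)+\xi_n ,
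\]
where $y-atJ_n\in M$, and $(\xi_n)_n=a\rho(t)+U_t\xi$ in $\mathcal H$. By \eqref{eq-error}, there are arbitrarily large $n$ with $\|\xi_n\|_2^2\le\|\xi\|_2^2+\epsilon(t)t^2$. Also
\[
\|\alpha_t^n\beta(x_j)-x_j\|_2\le\|\beta(x_j)-x_j\|_2+\|\alpha^n_t(x_j)-x_j\|_2,
\]
and the last term is as small as we wish.

Given $L>0$, take $t$ so small that $(L+1)\epsilon(t)\le1$. Start from $\beta=\mathrm{id}$ and repeat this step $\lceil L/t^2\rceil$ times. At the end $a\le e^{-L}$ and $\|\xi\|_2^2\le(L+1)\epsilon(t)$. Choosing first $L$ large and then $t$ small, we obtain trace-preserving automorphisms $\beta$ for which
\[
\|\beta(x_j)-x_j\|_2\quad(1\le j\le l)\qquad\text{and}\qquad\|\beta(s)-E_M\beta(s)\|_2
\]
are arbitrarily small. Here $E_M$ is the conditional expectation onto $M$.

{\it Step 4: the isomorphism.} This is the intertwining argument of \cite{OA,Sh2,Sh3}. Since $\|E_M\beta(s)\|\le2$, the element $\beta(P(x,s))$ is close to $P(x,E_M\beta(s))\in M$ for any fixed polynomial $P$. So any element of $N$ can be moved arbitrarily near $M$ by an automorphism that almost fixes a prescribed finite subset of $M$.

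Let $(z_k)$ list a countable $L^2$-dense subset of $N$, each element infinitely often, and let $\theta_0=\mathrm{id}$. Inductively choose $\theta_k=\theta_{k-1}\beta_k^{-1}$ and $y_k\in M$ such that
\[
\|\theta_k(y_k)-z_k\|_2<2^{-k},\qquad\|\theta_k(y)-\theta_{k-1}(y)\|_2<2^{-k}
\]
for $y\in\{x_1,\dots,x_l,y_1,\dots,y_{k-1}\}$. On $M$ the $\theta_k$ converge pointwise in $L^2$ to a trace-preserving embedding $\theta:M\to N$, and $\|\theta(y_k)-z_k\|_2\le2^{1-k}$. So the von Neumann subalgebra $\theta(M)$ is $L^2$-dense, and therefore equals $N$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-iso}.}
We use the following known results. If $\Gamma$ is a free product of finitely or countably many cyclic groups and is not virtually cyclic, then $L(\Gamma)\simeq L(\F_r)$ for some $1<r\le\infty$, with $r$ finite when there are finitely many factors \cite{Dy1}. Moreover $L(\F_r)*L(\Z)\simeq L(\F_{r+1})$, and the factors $L(\F_r)$, $1<r\le\infty$, are either all isomorphic or pairwise non-isomorphic \cite{Dy2,Ra}.

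If $G$ is cocompact, Propositions \ref{prop-fill} and \ref{prop-absorb} give $L(G,\mu)\simeq L(\tG)\simeq L(\F_r)$ with $r$ finite. Proposition \ref{prop-absorb} then also gives $L(\F_r)\simeq L(\F_{r+1})$. So the first alternative holds, which recovers the theorem of \cite{OA}, and $L(G,\mu)\simeq L(\F_\infty)$.

If $G$ is not cocompact, it is the fundamental group of a noncompact orientable $2$-orbifold, hence a free product of cyclic groups. Then $\mu$ is a coboundary, and $L(G,\mu)\simeq L(G)\simeq L(\F_r)\simeq L(\F_\infty)$. \qed

\end{document}
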